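# Mass production of Boolean functions at the Shannon–Lupanov cost for $2^{n-n^{\varepsilon}}$ copies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Uhlig's theorem says that any Boolean function of $n$ variables can be evaluated on $2^{o(n/\log n)}$ independent inputs by a circuit with $(1+o(1))2^n/n$ gates. This is the asymptotic cost of a single evaluation of a typical function. We prove the same bound, with the same leading constant 1, for $2^{n-n^{\varepsilon}}$ inputs and every fixed $\varepsilon>0$. The bound fails for $2\cdot 2^n/n^2$ inputs, so this determines the logarithm of the largest admissible number of copies up to an additive $n^{o(1)}$. The main tool is a noncommutative analogue of the high-rate batch codes of Dimakis, Gál, Rawat and Song. Its symbols are permutations stored in the wiring of the circuit, and its repair groups are directed paths.

## 1. Introduction

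Circuits consist of NOT gates and two-input AND and OR gates. Let $\operatorname{size}(F)$ be the least number of gates needed to compute $F$. Logarithms are to base 2. For $f:\{0,1\}^n\to\{0,1\}$, put
$$f^{\times k}(x_1,\dots,x_k)=(f(x_1),\dots,f(x_k)).$$

By the theorems of Shannon and Lupanov [12, 10], every $f$ has size at most $(1+o(1))2^n/n$, and almost every $f$ has size at least $(1-o(1))2^n/n$. The *mass production problem* asks how many copies of an arbitrary $f$ can be computed within this same budget.

### Previous results

- Uhlig [13, 14] proved $\operatorname{size}(f^{\times k})\le(1+o(1))2^n/n$ for $k=2^{o(n/\log n)}$. This is still the range quoted in recent work, including the quantum analogues [9, 7].
- Paul [11] showed that the cost per copy is polynomial in $n$ when $k$ is large enough.
- The multiselection circuits of Holmgren and Rothblum [6] give $\operatorname{size}(f^{\times k})=O(2^n+kn^3)$. This allows very large $k$, but is a factor of order $n$ above the Shannon–Lupanov bound.

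I also recall an unrefereed 2026 manuscript of S. Schlesinger that uses high-rate codes to handle $k=2^{\gamma n}$, for fixed $\gamma<1$, with about $\frac1{1-\gamma}\cdot 2^n/n$ gates. I have not verified that statement, and nothing below depends on it. Theorem 1 improves on it in both the range and the constant.

### New results

**Theorem 1.** There is an absolute constant $c_0$ such that the following holds with $\kappa(n)=2^{c_0(\log\log n)^3}$. For every $f:\{0,1\}^n\to\{0,1\}$ and every $k\le 2^{n-\kappa(n)}$,
$$\operatorname{size}(f^{\times k})\le\Big(1+O\Big(\frac1{\log\log n}\Big)\Big)\frac{2^n}{n}.$$

Since $\kappa(n)=n^{o(1)}$, the theorem covers $k\le2^{n-n^\varepsilon}$ for every fixed $\varepsilon>0$ and large $n$. The circuits are deterministic and correct on every input.

The constant 1 is optimal already for $k=1$. The range is nearly optimal too. If $f$ depends on all its variables, then connecting $kn$ inputs to $k$ outputs takes at least $k(n-1)$ gates. So the conclusion fails for $k\ge 2\cdot2^n/n^2$. I do not resolve the window between $2^{n-\kappa(n)}$ and $2^n/n^2$.

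The theorem also gives savings for functions that have nothing in common.

**Corollary 2.** Fix $a>0$, and let $k$ be a power of two with $\log k\le m^a$. Any $k$ Boolean functions $f_1,\dots,f_k$, on pairwise disjoint sets of $m$ variables, can be computed together with
$$(1+o(1))\,\frac{k\,2^m}{m+\log k}$$
gates as $m\to\infty$.

*Proof.* Apply Theorem 1 to $f(i,x)=f_i(x)$ with $n=m+\log k$, and hard-wire the indices. Here $k=2^{n-m}$, and $\kappa(n)\le m$ for large $m$. ∎

For example, $2^{m^2}$ independent random functions cost at most $(1+o(1))2^m/m^2$ gates each when computed together. A typical one costs about $2^m/m$ alone.

### The idea

Uhlig's proof can be read as a batch code in the sense of [8]. It encodes the truth table into pieces so that each piece receives at most one request, and then builds a Lupanov circuit for each piece. With at least $k$ pieces of equal size, this costs at least about $2^n/(n-\log k)$ gates, however good the code is. So that method cannot keep the constant 1 once $\log k=\Omega(n)$. To do so, almost every gate must store about $n$ bits in its wiring while carrying only one bit of signal.

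Dimakis, Gál, Rawat and Song [3] build batch codes of rate $1-o(1)$ from dense graphs without short cycles. Density gives every symbol many repair groups at negligible redundancy. The absence of short cycles controls how those groups interfere. We apply the idea of many repair groups at high rate to the wiring of the circuit:

- A stored symbol is a permutation, realized as a bundle of wires.
- A repair group is a path whose permutations multiply to the desired one. Several such paths let several bits travel along one data permutation at almost no extra cost.
- A uniqueness condition on paths, (N2) below, loosely resembles the exclusion of short cycles. It keeps these bits from mixing.

The parity checks of [3] do not carry over unchanged. From a check $g_1\cdots g_r=1$ one recovers $g_i^{-1}=g_{i+1}\cdots g_rg_1\cdots g_{i-1}$, and an acyclic circuit cannot follow all these cyclic orders. Section 3 constructs a replacement in which all repair groups respect one order.

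Section 4 turns this into a table of optimal size that never answers wrongly, but may fail to answer when two requests interfere. Section 5 removes these failures.

## 2. Standard tools

**Lemma 3 (lookup).** Suppose keys and values have $O(n)$ bits and $p+q\le 2^{O(n)}$. There is a circuit with $O((p+q)n^3)$ gates that takes $p$ key–value pairs and $q$ query keys. For each query it returns the value of some pair with that key, or reports that there is none.

*Proof.* Sort all records by key, placing pairs before queries with the same key. Batcher's network [1] uses $O((p+q)n^2)$ comparators, each of size $O(n)$. Scan the sorted list, carrying the last pair seen, and answer each query from it. Then sort back. ∎

In the same way, a list can be sorted, scanned, compacted or freed of duplicates at a cost of $n^{O(1)}$ gates per record. Lists of variable length are padded with blanks.

We also use systematic Reed–Solomon codes. Regard $a$ data symbols as the values of a polynomial of degree less than $a$ at $a$ fixed points. Its values at $a'$ further points are the *parity symbols*. Any $a'$ erasures can be corrected by selecting $a$ surviving values, interpolating, and evaluating. Interpolation and evaluation at $a$ arbitrary distinct points can be done by straight-line programs with $O(a\log^3(2a))$ field operations [4, Chapters 8 and 10].

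## 3. An ordered code over an arbitrary group

A **network** consists of the following data.

- A finite acyclic directed multigraph.
- A finite partially ordered set of *lanes*. Each lane $\ell$ has a source $S_\ell$ with no incoming arcs and a sink $T_\ell$ with no outgoing arcs. These vertices are all distinct. A *through-path* is a path from one of these sources to one of these sinks.
- A finite set of *items*. For each item $d$ and lane $\ell$ there is a designated path $R(d,\ell)$ from $S_\ell$ to $T_\ell$, called a *route*.
- A finite set $\Sigma$, and a nonempty *signature* $\sigma(\cdot)\subseteq\Sigma$ for each arc and each item.

We require three properties. Products along a path are taken from left to right.

**(N1)** The arcs of any through-path $Q$ have pairwise disjoint signatures. Writing $\sigma(Q)$ for their union, we have $\sigma(R(d,\ell))=\sigma(d)$.

**(N2)** If a path $Q$ from $S_\ell$ to $T_{\ell'}$ has $\sigma(Q)=\sigma(d)$, then $\ell\le\ell'$. If moreover $\ell=\ell'$, then $Q=R(d,\ell)$.

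**(N3)** Let $\varphi:G\to\Gamma$ be a homomorphism from any group onto an abelian group. Let $\chi:\Sigma\to\Gamma$ be any map, extended to subsets by summation. Suppose elements $g_d\in G$ satisfy $\varphi(g_d)=\chi(\sigma(d))$. Then there are arc labels $\lambda(a)\in G$ with $\varphi(\lambda(a))=\chi(\sigma(a))$ whose product along $R(d,\ell)$ is $g_d$, for all $d$ and $\ell$.

Property (N3) says that the arcs encode the data $(g_d)$, with one repair path per lane for each item. The rate of this code is the number of items divided by the number of arcs.

### 3.1 Two lanes

**Lemma 4.** Let $J\ge2$ and $\Lambda=2^J$. There is a network with lanes $0<1$, exactly $J(J-1)\Lambda$ items, at most $(J+3)(J+4)\Lambda$ arcs, and $|\Sigma|=O(J^2\Lambda)$.

*Proof.* **Words.** Take letters $e(i,j)$ for $i\in\mathbb Z$ and $1\le j\le J$, and two more letters $\alpha,\omega$. The *time* of $e(i,j)$ is $i+2^{j-1}$, so exactly $J$ letters have any given time. The letters $\alpha,\omega$ have no time. Let $W(i,0)$ be the empty word, and define
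$$W(i,j)=W(i,j-1)\;e(i,j)\;W(i+2^{j-1},j-1).\tag{1}$$
By induction, $W(i,j)$ has one letter at each of the times $i+1,\dots,i+2^j-1$, in that order.

By (1), $W(i,j)$ is a prefix of $W(i,J)$. It is also a suffix of $W(i',J)$, where $i'=i+2^j-\Lambda$. Write
$$W(i',J)=P\,W(i,j),\qquad W(i,J)=W(i,j)\,P'.$$

The items are the pairs $d=(i,j)$ with $1\le i\le J\Lambda$ and $1\le j\le J-1$. The word of item $d$ is
$$X_d=\alpha\,P\,W(i,j)\,P'\,\omega .$$
It has $2\Lambda-1-2^j\le2\Lambda-3$ timed letters.

**Graph.** Take vertices $S_0,S_1,T_0,T_1$, and $V_\tau$ for $-\Lambda\le\tau\le(J+1)\Lambda$. Include the following arcs whenever their endpoints exist. Each arc carries a word.

| Arc | Word |
|---|---|
| $V_{\tau-1}\to V_\tau$ ($J$ parallel arcs) | one letter of time $\tau$, a different one on each arc |
| $S_0\to V_\tau$ | $\alpha$ |
| $V_\tau\to T_0$ | $W(\tau,J)\,\omega$ |
| $S_1\to V_\tau$ | $\alpha\,W(\tau-\Lambda+1,J)$ |
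| $V_\tau\to T_1$ | $\omega$ |

There are at most $(J+3)\Lambda$ vertices $V_\tau$, and hence at most $(J+3)(J+4)\Lambda$ arcs. Let $\Sigma$ be the set of letters occurring on arcs. The signature of an arc or an item is the set of letters in its word.

**Routes.** The route $R(d,0)$ goes from $S_0$ to $V_{i'}$, spells $P$ one letter at a time, and goes from $V_i$ to $T_0$. The route $R(d,1)$ goes from $S_1$ to $V_{i+2^j-1}$, spells $P'$ one letter at a time, and goes from $V_{i+\Lambda-1}$ to $T_1$. Both routes spell $X_d$.

**(N1).** Every through-path spells $\alpha$, then letters of consecutive increasing times, then $\omega$. So no letter repeats. It also follows that the signature of a through-path determines its word.

**(N2).** A path from $S_1$ to $T_0$ has at least $2\Lambda-2$ timed letters, so it cannot spell $X_d$. A path from $S_0$ to $T_0$ is determined by its word: the last $\Lambda-1$ timed letters lie on its last arc, and each earlier timed letter has its own arc. Symmetrically, a path from $S_1$ to $T_1$ is determined by its word.

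**(N3).** Extend $\chi$ by zero to letters outside $\Sigma$, and additively to words. Choose $\bar\alpha,\bar\omega\in G$ with images $\chi(\alpha),\chi(\omega)$ under $\varphi$. Put $w(i,0)=1$. For each pair $(i,j)$ with $1\le j\le J$ that is not an item, choose any $w(i,j)\in G$ with image $\chi(W(i,j))$. This fixes all the elements $w(i,J)$.

For an item $d=(i,j)$, put
$$w(i,j)=w(i,J)\,\bar\omega\,g_d^{-1}\,\bar\alpha\,w(i',J).\tag{2}$$
Its image under $\varphi$ is
$$\chi(W(i,J))+\chi(\omega)-\chi(X_d)+\chi(\alpha)+\chi(W(i',J))=\chi(W(i,j)).$$

Give $\alpha,\omega$ the values $\bar\alpha,\bar\omega$, and give $e(i,j)$ the value
$$w(i,j-1)^{-1}\,w(i,j)\,w(i+2^{j-1},j-1)^{-1}.$$
By (1), this value has image $\chi(e(i,j))$. By induction on $j$, the word $W(i,j)$ evaluates to $w(i,j)$.

Label each arc by the value of its word. Both routes of $d$ then have product
$$\bar\alpha\,w(i',J)\,w(i,j)^{-1}\,w(i,J)\,\bar\omega,$$
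which equals $g_d$ by (2). ∎

### 3.2 Many lanes

The next step is the analogue of Uhlig's recursion, and of the composition of batch codes in [8].

**Lemma 5.** Given networks $\mathcal N$ and $\mathcal N'$, there is a network whose lanes, items, arcs and signature universe are the Cartesian products of those of $\mathcal N$ and $\mathcal N'$. Its lanes have the product order.

*Proof.* Take a vertex $(x,\ell')$ for each vertex $x$ of $\mathcal N$ and each lane $\ell'$ of $\mathcal N'$. For each arc $a:x\to y$ of $\mathcal N$, insert a fresh copy of $\mathcal N'$. Identify its source in lane $\ell'$ with $(x,\ell')$ and its sink in lane $\ell'$ with $(y,\ell')$. The resulting graph is acyclic.

Lane $(\ell,\ell')$ has source $(S_\ell,\ell')$ and sink $(T_\ell,\ell')$. Arc $(a,a')$ has signature $\sigma(a)\times\sigma'(a')$, and item $(d,d')$ has signature $\sigma(d)\times\sigma'(d')$. The route of $(d,d')$ in lane $(\ell,\ell')$ follows $R(d,\ell)$, using $R'(d',\ell')$ inside each copy.

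A through-path projects to a through-path $Q=a_1\cdots a_r$ of $\mathcal N$. It crosses the copy for $a_i$ along a through-path $Q_i$ of $\mathcal N'$. Its arc signatures are therefore pairwise disjoint, with union
$$\bigsqcup_{i=1}^r\ \sigma(a_i)\times\sigma'(Q_i).\tag{3}$$
This proves (N1).

Suppose (3) equals $\sigma(d)\times\sigma'(d')$. All factors are nonempty and the sets $\sigma(a_i)$ are disjoint. Hence $\sigma(Q)=\sigma(d)$, and $\sigma'(Q_i)=\sigma'(d')$ for every $i$. By (N2) for the two factors, each of $Q,Q_1,\dots,Q_r$ ends in a lane at least as large as its starting lane. So the whole path does too. If the whole path starts and ends in the same lane, then none of these paths changes lane, and each is the designated route. This proves (N2).

For (N3), first fix $d'$. Apply (N3) in $\mathcal N$ to the data $(g_{d,d'})_d$ and the map $z\mapsto\chi(\{z\}\times\sigma'(d'))$. This gives labels $\mu(a,d')$ with image $\chi(\sigma(a)\times\sigma'(d'))$.

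Next fix $a$. Apply (N3) in $\mathcal N'$ to the data $(\mu(a,d'))_{d'}$ and the map $z'\mapsto\chi(\sigma(a)\times\{z'\})$. This gives labels $\lambda(a,a')$ with image $\chi(\sigma(a)\times\sigma'(a'))$. Their product along a route of $(d,d')$ is the product of the $\mu(a,d')$ along $R(d,\ell)$, which is $g_{d,d'}$. ∎

**Proposition 6.** For every $t\ge2$ there is a network with $t$ pairwise incomparable lanes, $N$ items and $M$ arcs, where
$$M\le\big(1+O(1/\log t)\big)N,\qquad M,\,N,\,|\Sigma|\le2^{O(\log^3t)}.$$
In this network, the only through-paths with signature $\sigma(d)$ are the routes of $d$.

*Proof.* Let $s=2\lceil\log t\rceil$ and $J=s^2$. Take the $s$-fold product of the network of Lemma 4. Then $M/N\le(1+O(1/J))^s=1+O(1/s)$, and all three sizes are $2^{O(Js)}$.

The lanes form the cube $\{0,1\}^s$. Its middle layer is an antichain of size at least $2^{s/2}\ge t$. Keep $t$ lanes of this layer, and regard the other sources and sinks as ordinary vertices. The last assertion now follows from (N2). ∎

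## 4. A table of optimal size with detectable failures

**Proposition 7.** For large $m$ there is a number $K$ with $\log K\le2^{O((\log\log m)^3)}$ such that the following holds. For every $f:\{0,1\}^m\to\{0,1\}$ there is a *conflict graph* on $\{0,1\}^m$, of maximum degree at most $K$, such that for every $q\le2^m$ there is a circuit with these properties.

1. It has at most $\big(1+O(1/\log\log m)\big)2^m/m+q\,m^{O(1)}$ gates.
2. Given a list of at most $q$ addresses in $\{0,1\}^m$, it returns either $f(x)$ or "?" for each listed address $x$.
3. It returns $f(x)$ whenever no neighbour of $x$ is in the list.

The rest of this section is the proof.

### 4.1 Parameters

Put
$$L=\lceil\log m\rceil,\qquad C=m^5,\qquad w=\lceil\log(Lm)\rceil.$$
Take the network of Proposition 6 with $t=2w+2$ lanes. Then
$$M/N\le1+O(1/\log\log m),\qquad M,\,N,\,|\Sigma|\le2^{O((\log\log m)^3)}=m^{o(1)}.$$
Call $2w$ of the lanes *address lanes*. The other two are *answer lanes*, named $0$ and $1$.

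Let $\Gamma=(\mathbb Z_{C+1}^{\Sigma})^L$ and $U=LCN|\Gamma|$. Then $\log U=m^{o(1)}$. Let $v$ be the largest integer with $Uv2^vm^{10}\le2^m$, and put $D=\lceil2^m/(Uv2^v)\rceil$. Then $v=m-m^{o(1)}$ and $m^{10}\le D=O(m^{10})$.

Define
$$\Omega=\{0,1\}^v\times[D],\qquad Y=\Gamma\times\Omega.$$
Elements $y=(h,u)$ of $Y$ are called *sites*. Write $\operatorname{lab}(u)$, or $\operatorname{lab}(y)$, for the $\{0,1\}^v$-part of $u$.

Put $Z=LCN|Y|=U2^vD$. Then $2^m\le Zv\le(1+m^{-10})2^m$, so
$$Z=\big(1+O(m^{-1/2})\big)\,2^m/m.\tag{4}$$

By mixed-radix conversion, identify the addresses with distinct tuples $(y,i,c,d,b)$. Here $y\in Y$, $i\in[L]$, $c\in[C]$, $d$ is an item, and $b\in[v]$. Conversion costs $m^{O(1)}$ gates per address. We call $y$ the *site* of the address and $(i,c,d,b)$ its *request*.

After padding with zeros, the truth table consists of $Z$ words $F(y,i,c,d)\in\{0,1\}^v$. The index $b$ selects a bit of a word.

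### 4.2 Storing the table in permutations

Let $H:\Omega\to\{0,1\}^v$ be a random $\mathbb F_2$-affine function of the binary encoding of its argument. Its values are uniform and pairwise independent.

Fix $(h,i,c,d)$ and $z\in\{0,1\}^v$, and count the $u\in\Omega$ with
$$F((h,u),i,c,d)\oplus H(u)=z.$$
This count has mean $D$ and variance at most $D$, so its expected excess over $D$ is at most $\sqrt D$. Fix an $H$ for which the total excess, over all $(h,i,c,d)$ and $z$, is at most $U2^v\sqrt D\le Z/m^5$.

Exactly $D$ elements of $\Omega$ have any given label. Hence there are permutations $\pi_{h,i,c,d}$ of $\Omega$ such that
$$\operatorname{lab}(\pi_{h,i,c,d}(u))=F((h,u),i,c,d)\oplus H(u)$$
for all but at most $Z/m^5$ words.

For $x=((h,u),i,c,d,b)$, define
$$f'(x)=\operatorname{lab}(\pi_{h,i,c,d}(u))_b .$$
Then $f(x)=f'(x)\oplus H(u)_b$ outside a fixed set of $O(2^m/m^5)$ addresses. Using Lemma 3 for this set, we can convert values of $f'$ into values of $f$ with $O(2^m/m^2)+q\,m^{O(1)}$ gates. It therefore suffices to build the circuit for $f'$.

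Let $G$ be the group of permutations of $Y$ of the form
$$(h,u)\mapsto(h+\gamma,\tau_h(u)),$$
where $\gamma\in\Gamma$ and each $\tau_h$ is a permutation of $\Omega$. We let $G$ act on the right. Sending such a permutation to $\gamma$ defines a surjective homomorphism $\varphi:G\to\Gamma$.

For $j\in[L]$ and $c\in[C]$, let $\chi_{j,c}:\Sigma\to\Gamma$ send $z$ to $c$ times the unit vector indexed by $z$ in the $j$th factor of $\Gamma$. For a set $A\subseteq\Sigma$, the element $\chi_{j,c}(A)$ is thus $c\mathbf 1_A$ in factor $j$ and zero in the other factors.

Let $\Phi_0^{c,d}$ be the identity. For $1\le j\le L$, define $\Phi_j^{c,d}\in G$ by
$$(h,u)\,\Phi_j^{c,d}=\Big(h+\sum_{j'\le j}\chi_{j',c}(\sigma(d)),\ \ \pi_{h,j,c,d}(u)\Big).$$
The element $g_{j,c,d}=(\Phi_{j-1}^{c,d})^{-1}\Phi_j^{c,d}$ has image $\chi_{j,c}(\sigma(d))$ under $\varphi$.

For each $(j,c)$, apply (N3) to these elements to obtain arc labels $\lambda_{j,c}$. Write $\lambda_{j,c}(Q)$ for their product along a through-path $Q$. By (N3) and (N1),
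$$\lambda_{j,c}(R(d,\ell))=g_{j,c,d},\qquad \varphi(\lambda_{j,c}(Q))=\chi_{j,c}(\sigma(Q)).\tag{5}$$

### 4.3 The circuit

Assign to each pair $(i,b)\in[L]\times[v]$ its own $w$-element set $E(i,b)$ of address lanes. This is possible because $\binom{2w}w\ge2^w\ge Lm$.

The circuit has wires $\mathrm{In}_j(y,\ell)$ for $1\le j\le L+1$ and $\mathrm{Out}_j(y,\ell)$ for $1\le j\le L$. A wire is *lit* if its value is 1.

**Loading.** Using Lemma 3, each site $y$ obtains the request of one listed address with site $y$, if there is one. If it obtains $(i,c,d,b)$, it lights $\mathrm{In}_1(y,\ell)$ exactly for $\ell\in E(i,b)$. The indicator vector of $E(i,b)$ is delivered with the request. A site with no request is *idle* and lights nothing.

**Stage $j$.** Take $C$ copies of the network, sharing their sources and sinks, and label copy $c$ by $\lambda_{j,c}$. Form the corresponding covering graph, as in [5]. It has a node $(p,y)$ for each vertex $p$ and site $y$. Each arc $p\to p'$ with label $\lambda$ gives the arcs $(p,y)\to(p',y\lambda)$ for all $y\in Y$.

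The node $(S_\ell,y)$ has value $\mathrm{In}_j(y,\ell)$. Every other node computes the OR of its in-neighbours, an empty OR being 0. The node $(T_\ell,y)$ is $\mathrm{Out}_j(y,\ell)$. This takes at most one gate per arc, so at most $CM|Y|$ gates. By construction:

> (∗) $\mathrm{Out}_j(y,\ell)$ is lit if and only if there are a lit wire $\mathrm{In}_j(y',\ell')$, a copy $c'$, and a path $Q$ from $S_{\ell'}$ to $T_\ell$ with $y'\lambda_{j,c'}(Q)=y$.

**Readout after stage $j$.** On address lanes, put $\mathrm{In}_{j+1}(y,\ell)=\mathrm{Out}_j(y,\ell)$. On the answer lane $\beta\in\{0,1\}$, put
$$\mathrm{In}_{j+1}(y,\beta)=\mathrm{Out}_j(y,\beta)\ \vee\bigvee_{b:\ \operatorname{lab}(y)_b=\beta}\ \ \bigwedge_{\ell\in E(j,b)}\mathrm{Out}_j(y,\ell).\tag{6}$$

**Return.** A site $y$ holding the request $(i,c,d,b)$ selects the two wires
$$\mathrm{In}_{L+1}(y\Phi_L^{c,d},\beta),\qquad \beta\in\{0,1\}.$$
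It does so with two $CN$-way multiplexers controlled by $(c,d)$. If exactly one of the two wires is lit, its lane $\beta$ is the result. Otherwise the result is "?".

Using Lemma 3 again, each listed address fetches the request and the result held at its site. It outputs that result if the request is its own, and "?" otherwise.

**Size.** Apart from $q\,m^{O(1)}$ gates, the costs are as follows.

| Part | Gates |
|---|---|
| Stages | $LCM\lvert Y\rvert=(M/N)Z$ |
| Readouts | $O(L\lvert Y\rvert vw)=O(Z/m^3)$ |
| Multiplexers | $O(CN\lvert Y\rvert)=O(Z/\log m)$ |
| Loading and fetching | $O(\lvert Y\rvert m^3)=O(Z/m^2)$ |

Together with (4), this proves property 1.

### 4.4 Correctness

Suppose site $y=(h,u)$ holds the request of $x=(y,i,c,d,b)$. Put $y_j=y\Phi_j^{c,d}$. Then $y_0=y$, $y_j=y_{j-1}g_{j,c,d}$, and $\operatorname{lab}(y_i)_b=f'(x)$.

**The correct answer always arrives.** By (5) and (∗), for all $j$ and $\ell$,
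$$\mathrm{Out}_j(y_j,\ell)\ \ge\ \mathrm{In}_j(y_{j-1},\ell).\tag{7}$$
So all lanes of $E(i,b)$ are lit at $y_i$ after stage $i$. By (6), the answer lane $f'(x)$ is then lit at $y_i$. By (6) and (7), it remains lit along $y_{i+1},\dots,y_L$.

This holds whatever the other sites do. Hence the result is $f'(x)$ or "?", which proves property 2.

**A lone request is answered.** Suppose all sites other than $y$ are idle. We claim that equality holds in (7).

Let $\mathrm{Out}_j(y_j,\ell)$ be lit, and take $y',\ell',c',Q$ as in (∗). The lit wire at $y'$ traces back to $y$ through stages $1,\dots,j-1$. These stages do not change the $j$th factor of $\Gamma$, so $y'$ and $y$ agree in that factor. Comparing $j$th factors in $y'\lambda_{j,c'}(Q)=y_j$ and using (5), we get
$$c'\,\mathbf 1_{\sigma(Q)}=c\,\mathbf 1_{\sigma(d)}\quad\text{in }\mathbb Z_{C+1}^\Sigma.$$
Both sets are nonempty and both scalars are nonzero. Hence $c'=c$ and $\sigma(Q)=\sigma(d)$. By Proposition 6, $\ell'=\ell$ and $Q=R(d,\ell)$. Then (5) gives $y'=y_{j-1}$, which proves the claim.

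It follows that the lit address lanes at each $y_j$ are exactly $E(i,b)$. The sets $E(\cdot,\cdot)$ are distinct and have equal size. So, along $y_1,\dots,y_L$, the only conjunction in (6) that is true is the one for $(i,b)$. The wrong answer lane is therefore never lit along this sequence, and the result is $f'(x)$.

**The conflict graph.** Say that a site $y$ *reaches* a site $z$ if
$$z=y\,\lambda_{1,c_1}(Q_1)\cdots\lambda_{L,c_L}(Q_L)$$
for some copies $c_j$ and through-paths $Q_j$. There are at most $\Pi=(C2^M)^L$ such products, and each is a permutation of $Y$. So every site reaches, and is reached by, at most $\Pi$ sites.

Join two distinct addresses if their sites reach a common site. In particular, distinct addresses with the same site are joined. The degree is at most $K=\Pi^2LCNv$, and
$$\log K=O\big(L(M+\log m)+\log N\big)\le2^{O((\log\log m)^3)}.$$

Suppose no neighbour of $x$ is listed. Then $y$ holds the request of $x$, and every other site that reaches $y_L$ is idle. The wires $\mathrm{In}_{L+1}(y_L,\cdot)$ depend only on the wires $\mathrm{In}_1$ at sites that reach $y_L$. They therefore have the same values as for a lone request. This proves property 3, and with it Proposition 7. ∎

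## 5. Removing the failures: proof of Theorem 1

A failed request cannot simply be repeated, since that would need a second copy of the table. Instead we read successive parts of the table in successive rounds, and use erasure codes within and across rounds. Each failure at least doubles the block that protects a request in later rounds. This is a form of iterative reweighting, as in [2].

### 5.1 Servers

Let $B$ be the least power of two with $B\ge n^6$, and put $m=n-5\log B$. Let $K$ be given by Proposition 7 for this $m$. If $c_0$ is large enough, then for large $n$ the hypothesis $k\le2^{n-\kappa(n)}$ implies
$$k\le\frac{2^m}{100B^3K}.\tag{8}$$

Arrange the $2^n=B^52^m$ bits of the truth table as symbols
$$T(r,s,z)\in\mathbb F_{2^B},\qquad r\in[B],\quad s\in[B^3],\quad z\in\{0,1\}^m.$$

*Server* $(r,s)$ consists of $B$ circuits from Proposition 7, with $q=3k$, one for each bit of $T(r,s,\cdot)$. A requested symbol is *erased* if any of its bits is returned as "?". The conflict graph of a server is the union of its $B$ conflict graphs, so it has degree at most $BK$.

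Since $m=n-O(\log n)$, all the servers together have
$$\Big(1+O\Big(\frac1{\log\log n}\Big)\Big)\frac{2^n}n+k\,n^{O(1)}\tag{9}$$
gates. Each server will be used exactly once.

**Lemma 8.** For each $r$ there are permutations $\rho_{r,s}$ of $\{0,1\}^m$, for $s\in[B^3]$, with the following property. For every $A\subseteq\{0,1\}^m$ with $|A|\le3k$, at most $B|A|$ pairs $(s,y)\in[B^3]\times A$ are *jammed*. Here $(s,y)$ is jammed if $\rho_{r,s}(y)$ has a neighbour in $\rho_{r,s}(A)$ in the conflict graph of server $(r,s)$.

*Proof.* Choose the permutations independently and uniformly at random. Fix $A$ of size $a$, with $1\le a\le3k$. For each $s$ in turn, reveal the values $\rho_{r,s}(y)$, for $y\in A$, in increasing order of $y$.

Condition on everything revealed so far. By (8), the probability that the next value is adjacent to an earlier value for the same $s$ is at most
$$\frac{aBK}{2^m-a}\le\frac1{16B^2}.$$
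So the probability that this happens for at least $Ba/2$ pairs is at most
$$\binom{B^3a}{Ba/2}(16B^2)^{-Ba/2}\le(2e/16)^{Ba/2}\le2^{-Ba/2}.$$

Revealing the values in decreasing order gives the same bound for adjacency to a later value. Every jammed pair is of at least one of these two kinds. The probability that some $A$ violates the lemma is therefore at most
$$\sum_{a\ge1}2^{ma}\cdot2\cdot2^{-Ba/2}<1.\qquad∎$$

Fix these permutations, and put $X(r,s,y)=T(r,s,\rho_{r,s}(y))$. The servers and their conflict graphs were fixed first and do not depend on this choice.

### 5.2 Auxiliary tables

A *block* is the set of all strings in $\{0,1\}^m$ with a given prefix. The *parent* of a block is obtained by deleting the last bit of the prefix. We store the following data.

1. For each $r$ and each block $I$, we store $B^2|I|$ Reed–Solomon parity symbols for the $B^3|I|$ symbols $X(r,s,y)$ with $s\in[B^3]$ and $y\in I$.
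2. For each $(s,y)$, we store $n$ Reed–Solomon parity symbols for the $B$ symbols $X(r,s,y)$ with $r\in[B]$.
3. We store the tables of all the permutations $\rho_{r,s}$ and their inverses.

The field $\mathbb F_{2^B}$ is large enough for these codes. The first kind of data has $(m+1)2^n/B$ bits, and the second has $n2^n/B$ bits. The third has $2\cdot2^n/B$ entries of $m$ bits each.

We access all of it through Lemma 3, with one hard-wired pair per parity bit or permutation entry. The block parities and the tables of $\rho_{r,s}$ are kept in separate tables for each $r$. In this way every table is consulted only once, with a batch of $k\,n^{O(1)}$ queries. The total cost is
$$O(n^4\,2^n/B)+k\,n^{O(1)}=O(2^n/n^2)+k\,n^{O(1)}.\tag{10}$$

### 5.3 The decoding procedure

Using the inverse permutations, translate each of the $k$ inputs into a request for one bit of some symbol $X(r,s,y)$. Let $A_1$ be the set of values $y$ that occur, so $|A_1|\le k$.

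For $r=1,\dots,B$, perform the following round.

1. For every $s$, ask server $(r,s)$ for the addresses $\rho_{r,s}(y)$ with $y\in A_r$.
2. Partition $A_r$ into the maximal blocks contained in it. Call such a block $I$ *good* if at most $B^2|I|$ of its symbols were erased in this round, and *bad* otherwise.
3. For each good block $I$, use its parity symbols to recover all $X(r,s,y)$ with $s\in[B^3]$ and $y\in I$.
4. Let $A_{r+1}$ be the union of $A_r$ with the parents of the bad blocks.

Servers never return a wrong value, so step 3 is correct.

**The sets stay small.** Suppose $|A_r|\le3k$. Every erased symbol corresponds to a jammed pair, so round $r$ has at most $B|A_r|$ erasures by Lemma 8. The bad blocks therefore have total size at most $|A_r|/B$. Each has a parent, because $3k<2^m$. Adding the parent of $I$ adds at most $|I|$ elements, so
$$|A_{r+1}|\le(1+1/B)|A_r|.$$
By induction, $|A_r|\le(1+1/B)^Bk<3k$ in every round.

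**Each request fails in few rounds.** Fix $y\in A_1$. The maximal block of $A_r$ containing $y$ never shrinks as $r$ increases. It at least doubles after each round in which it is bad. So it is bad in at most $m\le n$ rounds.

Consequently, for every $s$, all but at most $n$ of the symbols $X(1,s,y),\dots,X(B,s,y)$ are recovered, and the missing positions are known. For each of the $k$ inputs, the parity symbols of the second kind now recover the requested symbol, and hence the requested bit. The procedure is correct on every input.

### 5.4 The remaining gates

Represent each $A_r$ as a sorted list without duplicates, padded to length $3k$. A block of size $2^j$ is contained in $A_r$ exactly when $2^j$ entries have its prefix. So $O(m)$ scans find the maximal block containing each entry. Further scans count erasures.

For each $j$, there are at most $\lfloor3k/2^j\rfloor$ maximal blocks of size $2^j$. In each round we provide that many Reed–Solomon decoders for blocks of this size. By Section 2, each decoder has $2^jn^{O(1)}$ gates, since an operation in $\mathbb F_{2^B}$ costs $n^{O(1)}$ gates. Symbols are routed to and from the decoders by sorting and by Lemma 3, one bit position at a time.

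To form $A_{r+1}$, each entry of a bad block emits the string obtained by flipping the last bit of that block's prefix. We merge these strings with $A_r$ and remove duplicates.

There are $B=n^{O(1)}$ rounds and $m+1$ block sizes. The final decoding costs $n^{O(1)}$ gates per input. So all these steps together use $k\,n^{O(1)}$ gates.

Adding (9) and (10), we obtain
$$\operatorname{size}(f^{\times k})\le\Big(1+O\Big(\frac1{\log\log n}\Big)\Big)\frac{2^n}n+k\,n^{O(1)}.$$
Since $k\le2^{n-\kappa(n)}$ and $\kappa(n)/\log n\to\infty$, the last term is $O(2^n/n^2)$. This proves Theorem 1. ∎

## References

[1] K. E. Batcher, Sorting networks and their applications, *AFIPS Spring Joint Computer Conference*, 1968.

[2] K. L. Clarkson, Las Vegas algorithms for linear and integer programming when the dimension is small, *J. ACM* 42 (1995).

[3] A. G. Dimakis, A. Gál, A. S. Rawat and Z. Song, Batch codes through dense graphs without short cycles, arXiv:1410.2920; *IEEE Trans. Inform. Theory* 62 (2016).

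[4] J. von zur Gathen and J. Gerhard, *Modern Computer Algebra*, 3rd ed., Cambridge University Press, 2013.

[5] J. L. Gross and T. W. Tucker, Generating all graph coverings by permutation voltage assignments, *Discrete Math.* 18 (1977).

[6] J. Holmgren and R. Rothblum, Linear-size Boolean circuits for multiselection, *CCC 2024*, LIPIcs 300, article 11.

[7] W. J. Huggins, T. Khattar and N. Wiebe, Productionizing quantum mass production, arXiv:2506.00132.

[8] Y. Ishai, E. Kushilevitz, R. Ostrovsky and A. Sahai, Batch codes and their applications, *STOC 2004*.

[9] W. Kretschmer, Quantum mass production theorems, arXiv:2212.14399.

[10] O. B. Lupanov, A method of circuit synthesis, *Izv. VUZ Radiofizika* 1 (1958).

[11] W. J. Paul, Realizing Boolean functions on disjoint sets of variables, *Theoret. Comput. Sci.* 2 (1976), 383–396.

[12] C. E. Shannon, The synthesis of two-terminal switching circuits, *Bell System Tech. J.* 28 (1949).

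[13] D. Uhlig, On the synthesis of self-correcting schemes from functional elements with a small number of reliable elements, *Math. Notes* 15 (1974).

[14] D. Uhlig, Networks computing Boolean functions for multiple input values, in *Boolean Function Complexity*, Cambridge University Press, 1992, 165–173.
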